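\documentclass{amsart}
\usepackage{amssymb}
\title{Differential Isomorphism of Smooth Affine Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\Spec}{Spec}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
A fiberwise Fourier transform is used to construct non-isomorphic smooth affine varieties, of every dimension greater than one, with isomorphic rings of differential operators. Smooth affine surfaces are classified up to isomorphism of these rings, except for those fibered by affine lines over $\Aff^1$ or $\PP^1$.
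\end{abstract}

\maketitle

\section{Introduction}

The ring $\cD(X)$ of differential operators on a smooth complex affine variety $X$ is filtered by order, and the bottom term of the filtration is the coordinate ring of $X$. Whether $X$ can still be recovered once the filtration is forgotten is the differential isomorphism problem, surveyed by Berest and Wilson in \cite{BW2}.

If singularities are allowed, the answer is no. Counterexamples were found by Levasseur, Smith and Stafford \cite{LSS} and, among curves, by Letzter \cite{Le}. The case of curves is now completely understood \cite{BW1}. In particular a smooth affine curve is determined by its ring, as follows from Makar-Limanov's study of ad-nilpotent operators \cite{ML}.

For smooth affine varieties of higher dimension the problem has, to our knowledge, remained open. Tikaradze \cite{Ti} showed that even a Morita equivalence between $\cD(X)$ and $\cD(Y)$ forces the cotangent bundles to be isomorphic as symplectic varieties. In the other direction, the Fourier transform identifies rings of twisted operators on a vector bundle and on its dual \cite{Br}, and on certain pairs of toric varieties \cite{FR}. These results do not decide when two given rings are isomorphic.

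The main result of this paper (Theorem~\ref{thm:main}) decides this for every smooth affine surface that is not fibered by affine lines over $\Aff^1$ or $\PP^1$, and so for every irrational one. Such a surface is determined by its ring unless it is fibered by affine lines over an affine curve. In that case the ring remembers exactly three things: the curve, the multiplicities of the components of the fibers, and the canonical class up to rational combinations of fibers. The sufficiency of these invariants also holds over $\Aff^1$. It follows that the Danielewski surfaces $t^nz=w^2-1$, $n\ge1$, no two of which are homeomorphic, all have the same ring of differential operators. This answers the question for smooth varieties in the negative, in every dimension greater than one (Corollary~\ref{cor:dan}).

Our tool is a fiberwise Fourier transform composed with conjugations by exponentials. The anti-isomorphism with which we compute it is of the kind used by G\'omez-Ullate, Kasman, Kuijlaars and Milson \cite{GKKM} to find recurrence relations for exceptional Hermite polynomials, and it goes back to \cite{KR,BHY}. Two rings of operators that have the same effect on one function are anti-isomorphic. Here the function is $e^{-xy+g(x)+h(y)}$, whose coefficients vary along a curve, and poles along the fibers are cancelled by the choice of $g$ and $h$. With constant coefficients, kernels of this kind appear in \cite{BHY}. The way we choose $g$ and $h$ is inspired by Danielewski's fiber product argument for cylinders \cite{Da}; see \cite{FKZ} for its later development. For the converse we borrow reduction modulo $p$ from \cite{Ts,BK,Ti}, and from the algebraic index theorem \cite{NT,FFS} the use of the cyclic cocycle of the Weyl algebra.

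\section{Background}

\subsection{Differential Operators}

Throughout, a \emph{surface} is an irreducible smooth affine surface over $\C$, and isomorphisms of rings are $\C$-linear. The Gelfand--Kirillov dimension of $\cD(X)$ is $2\dim X$, so nothing is lost by comparing surfaces only with surfaces.

The ring $\cD(X)$ is a Noetherian domain, and isomorphisms will be extended to division rings of fractions without comment. Its associated graded ring is $\cO(T^*X)$. The subring $\cO(X)$ is maximal commutative, and its elements are \emph{ad-nilpotent}, meaning that $\ad f$ is locally nilpotent on $\cD(X)$. If an operator is ad-nilpotent and has principal symbol $H$, then the derivation $\{H,\cdot\}$ of $\cO(T^*X)$ is locally nilpotent.

\subsection{Ruled Surfaces}

A \emph{ruling} of a surface $X$ is a surjective morphism $\pi:X\to C$ onto a smooth curve, affine or complete, whose general fiber is $\Aff^1$. We use three standard facts, all of which can be found in \cite{Mi}.
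\begin{enumerate}
\item[(R1)] If there is a dominant morphism $\Aff^1\times T\to X$ with $T$ a curve, then $X$ has logarithmic Kodaira dimension $-\infty$, and hence has a ruling \cite{Fu,MS}.
\item[(R2)] A ruling is trivial over a dense open subset of $C$. Every fiber is a disjoint union of affine lines, taken with multiplicities.
\item[(R3)] A flat affine scheme of finite type over a discrete valuation ring containing $\C$, both of whose fibers are affine lines, is the affine line over that ring \cite{KM}.
\end{enumerate}

Let $L=\C(C)$, and write the generic fiber as $\Spec L[x]$. The graph of $\pi$ embeds this fiber as a closed subscheme of $X\times\Spec L$, so $L[x]=L\cdot\cO(X)$. For a nonconstant $t\in L$ put
\[
W_x=L\langle x,\partial_x\rangle,\qquad R_x=W_x[\partial_t]=L\cdot\cD(X).
\]
Thus $W_x$ is the Weyl algebra over $L$, and it is the centralizer of $L$ in the ring $R_x$ of all differential operators on $L[x]$.

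By a \emph{component} we mean an irreducible component $F$ of a closed fiber, and $m_F$ denotes its multiplicity. A divisor is \emph{vertical} if it is a combination of components. The canonical divisor of $dt\wedge dx$ is vertical, and two vertical canonical divisors differ by the divisor of an element of $L$.

\begin{definition}
Let $X$ and $Y$ be ruled over the same curve $C$. A \emph{matching} is a bijection between their sets of components that preserves the base point and the multiplicity. We use it to identify vertical divisors on $X$ and $Y$. The matching is \emph{admissible} if, for vertical canonical divisors $K_X$ and $K_Y$, one has $K_X-K_Y=\pi^*E$ for some $\Q$-divisor $E$ on $C$.
\end{definition}

\subsection{Charts}

Fix a local parameter $t_c$ at each $c\in C$. For a component $F$ over $c$ let $s^{m_F}=t_c$, and put $\cO_F=\cO_{C,c}[s]$ and $L_F=L(s)$.

\begin{lemma}\label{lem:chart}
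There are $\phi_F\in L_F$ and $r_F\in L_F^*$ such that the substitution $x=\phi_F+r_Fx_F$ defines an \'etale morphism
\[
\Spec\cO_F[x_F]\to X\times_C\Spec\cO_{C,c}
\]
which maps the line $s=0$ isomorphically onto $F$. For all but finitely many $F$ one can take $m_F=1$ and $x_F=x$.
\end{lemma}

\begin{proof}
Remove the other components over $c$ from the target, which leaves it affine. Extend scalars to $\cO_F$ and normalize. Near a point of $F$ we have $t_c=uf^{m_F}$, with $u$ a unit and $f$ an equation of $F$, so the normalization adjoins $s/f=u^{1/m_F}$. It is therefore a finite \'etale cover, and its closed fiber is an \'etale cover of $F\cong\Aff^1$, that is, a disjoint union of copies of $F$. Remove all but one and apply (R3). The resulting coordinate $x_F$ generates $L_F[x]$, so it has degree one in $x$. The last claim follows from (R2).
\end{proof}

\begin{lemma}\label{lem:ML}
Suppose $p_F\in L_F[x]$ is given for each $F$, and that $p_F\in\cO_F[x_F]$ for all but finitely many $F$. Then there is $g\in L[x]$ such that $g-p_F\in\cO_F[x_F]$ for every $F$.
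\end{lemma}

\begin{proof}
The morphism of Lemma~\ref{lem:chart} is an isomorphism on each infinitesimal neighborhood of $F$. The components are disjoint, so the $p_F$ define a section of $\cO_X(D)/\cO_X$ for some effective vertical divisor $D$. This section lifts to $\cO_X(D)$ because $X$ is affine.
\end{proof}

Let $\nabla_F$ denote differentiation in $s$ with $x_F$ held fixed. Inside the ring of differential operators on $L_F[x]$, put
\[
W_F=\cO_F\langle x_F,\partial_{x_F}\rangle,\qquad R_F(e)=W_F[\nabla_F+e/s]\quad(e\in\Q).
\]
For a vertical $\Q$-divisor $E=\sum e_FF$ define the twisted ring
\[
\cD(X,E)=\{P\in R_x: P\in R_F(e_F)\text{ for all }F\}.
\]
Since the charts are \'etale, an operator lies in $R_F(0)$ exactly when it has no pole along $F$. Hence $\cD(X,0)=\cD(X)$. Finally, set
\[
\Delta_x=\sum_F\ord_s(r_F)\,F.
\]

When a second surface $Y$ is matched with $X$, we write its charts as $y=\chi_F+q_Fy_F$, and distinguish the other objects by superscripts. Since $dt\wedge dx=r_F\,dt\wedge dx_F$, we may take
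\begin{equation}\label{eq:canon}
K_X-K_Y=\Delta_x-\Delta_y=\sum_F\ord_s(r_F/q_F)\,F.
\end{equation}

\section{The Anti-Isomorphism}

In this section $L$ is any function field of one variable and $t\in L$ is nonconstant. A dot denotes $\partial_t$ applied to coefficients, and a prime denotes the derivative in $x$ or $y$. A \emph{phase} is an expression
\[
S=-xy+g(x)+h(y),\qquad g\in L[x],\quad h\in L[y].
\]
Put $\psi=e^S$, and let $P\mapsto P^*$ be the $L$-linear anti-automorphism of $W_x$ with $x^*=x$ and $\partial_x^*=-\partial_x$.

\begin{definition}
Let $\cF:R_x\to R_y$ be the isomorphism that fixes $L$ and $\partial_t$ and sends $x\mapsto-\partial_y$, $\partial_x\mapsto y$. With $\Ad(e^g)P=e^gPe^{-g}$, define
\[
\Phi_S=\Ad(e^h)\circ\cF\circ\Ad(e^g):R_x\to R_y.
\]
\end{definition}

This isomorphism does not depend on the choice of $t$, and it is compatible with finite extensions of $L$.

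\begin{prop}\label{prop:flat}
For each $P\in W_x$ there is a unique $\flat(P)\in W_y$ with $P\psi=\flat(P)\psi$. The map $\flat$ is an anti-isomorphism, and $\Phi_S(P)=\flat(P^*)$.

Moreover, let $a\in L[x]$ and $\tilde a\in L[y]$, and define $N\in W_y$ by
\[
(\partial_t+a\partial_x+\tilde a\partial_y+a')\psi=N\psi .
\]
Then $\Phi_S(\partial_t+a\partial_x)=\partial_t+\tilde a\partial_y-N$.
\end{prop}

\begin{proof}
The basis element $x^i(\partial_x-g')^j$ of $W_x$ sends $\psi$ to $x^i(-y)^j\psi$. So $P\mapsto P\psi$ is a bijection from $W_x$ onto $L[x,y]\psi$, and the same is true for $W_y$. As the two rings commute,
\[
P_1P_2\psi=P_1\flat(P_2)\psi=\flat(P_2)\flat(P_1)\psi .
\]
The homomorphisms $\Phi_S$ and $P\mapsto\flat(P^*)$ both send $x$ to $h'-\partial_y$ and $\partial_x+g'$ to $y$, so they agree on $W_x$.

For the last claim, $N=\flat(\dot g)+\dot h+\flat(\partial_x\circ a)+\tilde a\partial_y$. On the other hand $\Phi_S(\partial_t)=\partial_t-\dot h-\flat(\dot g)$ and $\Phi_S(a\partial_x)=-\flat(\partial_x\circ a)$. Adding these two formulas gives the result.
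\end{proof}

The phases we need are modeled on the heat kernel.

\begin{lemma}\label{lem:heat}
Let $x=\phi+ru$ and $y=\chi+qv$, with $\phi,\chi\in L$ and $r,q\in L^*$. Put $b=1/(rq)$, and let $S_0$ be the phase defined by
\begin{equation}\label{eq:g0}
g_0=\chi x+\frac{u^2}{2b},\qquad h_0=\phi y-\phi\chi+\frac{v^2}{2b}.
\end{equation}
If $\nabla_u$ and $\nabla_v$ denote differentiation in $t$ with $u$, respectively $v$, held fixed, then
\begin{gather*}
\Phi_{S_0}(u)=v-b\partial_v,\qquad \Phi_{S_0}(\partial_u)=\partial_v,\\
\Phi_{S_0}\Big(\nabla_u+\frac{\dot r}{2r}\Big)=\nabla_v+\frac{\dot q}{2q}+\frac{\dot b}{2}\,\partial_v^2 .
\end{gather*}
\end{lemma}

\begin{proof}
We have $S_0=(u-v)^2/(2b)$. Hence $u\psi=(v-b\partial_v)\psi$ and $-\partial_u\psi=\partial_v\psi$, which gives the first two formulas. Write $\nabla_u=\partial_t+a\partial_x$ and $\nabla_v=\partial_t+\tilde a\partial_y$, so that $a'=\dot r/r$. The derivative of $\psi$ with $u$ and $v$ held fixed is
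\[
-\frac{\dot b\,(u-v)^2}{2b^2}\,\psi=\Big(-\frac{\dot b}{2}\partial_v^2+\frac{\dot b}{2b}\Big)\psi .
\]
Since $\dot b/b=-\dot r/r-\dot q/q$, the operator $N$ of Proposition~\ref{prop:flat} equals $-\frac{\dot b}{2}\partial_v^2+\frac{\dot r}{2r}-\frac{\dot q}{2q}$. This gives the third formula.
\end{proof}

\section{Gluing Lemma and Isomorphisms}

Each component calls for its own heat kernel. The next lemma produces one phase that serves for all of them.

\begin{lemma}\label{lem:glue}
Let $X$ and $Y$ be ruled over $C$ and matched, and suppose that $\Delta_x+\Delta_y\le0$. Then there is a phase $S$ such that, for every vertical $\Q$-divisor $E$,
\[
\Phi_S\big(\cD(X,\tfrac12\Delta_x+E)\big)=\cD(Y,\tfrac12\Delta_y+E).
\]
\end{lemma}

\begin{proof}
By hypothesis $b_F=1/(r_Fq_F)$ lies in $\cO_F$ for every $F$. Let $g_F$ and $h_F$ be the polynomials \eqref{eq:g0} for the charts $u=x_F$ and $v=y_F$, and let $S_F$ be their phase. For all but finitely many $F$ we have $g_F=x^2/2$ and $h_F=y^2/2$. Lemma~\ref{lem:ML}, applied once on $X$ and once on $Y$, gives $g\in L[x]$ and $h\in L[y]$ with
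\[
g-g_F\in\cO_F[x_F],\qquad h-h_F\in\cO_F[y_F]\qquad\text{for all }F .
\]
Let $S=-xy+g+h$. Over $L_F$,
\[
\Phi_S=\Ad(e^{h-h_F})\circ\Phi_{S_F}\circ\Ad(e^{g-g_F}),
\]
and the outer factors preserve the rings $R_F^Y(e)$ and $R_F^X(e)$, respectively.

Now apply Lemma~\ref{lem:heat} with $L_F$ and $s$ in place of $L$ and $t$. The functions $b_F$ and $\dot b_F$ lie in $\cO_F$. So $\Phi_{S_F}$ maps $W_F^X$ onto $W_F^Y$, and it maps $\nabla_F^X+\dot r_F/(2r_F)$ to $\nabla^Y_F+\dot q_F/(2q_F)$ modulo $W_F^Y$. Since $\dot r_F/r_F\equiv\ord_s(r_F)/s$ modulo $\cO_F$, and likewise for $q_F$, we obtain
\[
\Phi_S\big(R_F^X(\tfrac12\ord_sr_F+e)\big)=R_F^Y(\tfrac12\ord_sq_F+e)
\]
for all $e$ and all $F$. Together with $\Phi_S(R_x)=R_y$, this proves the lemma.
\end{proof}

For a rational form $\omega=\alpha\,dt$ on $C$, let $\Gamma_\omega$ be the automorphism of $R_x$ (or $R_y$) that fixes the Weyl algebra and sends $\partial_t$ to $\partial_t-\alpha$. If $\omega$ has at most a simple pole at $c$, then $\Gamma_\omega$ maps $R_F(e)$ onto $R_F(e-m_F\res_c\omega)$ for each $F$ over $c$.

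\begin{prop}\label{prop:suff}
If $X$ and $Y$ are ruled over an affine curve $C$ and have an admissible matching, then $\cD(X)\cong\cD(Y)$.
\end{prop}

\begin{proof}
Replacing $y$ by $y/f$ subtracts $\pi^*\operatorname{div}f$ from $\Delta_y$. As $C$ is affine, we can choose a nonzero $f\in\cO(C)$ that vanishes to high order at any given finite set of points. So we may assume $\Delta_x+\Delta_y\le0$. By \eqref{eq:canon}, $\Delta_x-\Delta_y=\pi^*E_0$ for a $\Q$-divisor $E_0$ on $C$. Lemma~\ref{lem:glue} with $E=-\frac12\Delta_x$ gives
\[
\cD(X)\cong\cD(Y,-\tfrac12\pi^*E_0).
\]
On an affine curve there is a form $\omega$ with at most simple poles whose divisor of residues is $-\frac12E_0$. Then $\Gamma_\omega$ maps the ring on the right onto $\cD(Y)$.
\end{proof}

\section{Recovering the Ruling}

From now on $\Phi:\cD(X)\to\cD(Y)$ is an arbitrary isomorphism. The aim of this section is to show that $\Phi$ respects the base curve and the components.

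\begin{lemma}\label{lem:alt}
Either $\Phi(\cO(X))=\cO(Y)$, or each of $\cD(X)$, $\cD(Y)$ contains a function of the other surface as an operator of positive order. In the second case both surfaces are ruled.
\end{lemma}

\begin{proof}
If $\Phi(\cO(X))\ne\cO(Y)$, then neither ring contains the other, both being maximal commutative. So $\cD(X)$ has an ad-nilpotent element of positive order. The Hamiltonian flow of its symbol is an algebraic action of $\Aff^1$ on $T^*X$ which does not fix $\cO(X)$. Choose a point where the flow has nonzero projection to $X$, and a curve $T\subset T^*X$ through this point whose projection is transverse to that of the flow. Then $\Aff^1\times T\to X$ is dominant, and (R1) applies. The same argument works for $Y$.
\end{proof}

\begin{lemma}\label{lem:modp}
Let $X\to C$ and $Y\to C'$ be rulings, with function fields $L$ and $L'$ of the bases. If $C$ is neither $\Aff^1$ nor $\PP^1$, then $\Phi(L)\subset L'$.
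\end{lemma}

\begin{proof}
Write $f\in L$ as $f_1/f_2$ with $f_i\in\cO(X)$. Choose a dense affine open set $U\subset C'$ which has an \'etale coordinate and over which $Y$ is $U\times\Aff^1$, with fiber coordinate $y$. These data, together with $\Phi$ and $\Phi^{-1}$, are defined over a finitely generated subring $A\subset\C$. Here $\cD$ means the ring generated by functions and vector fields subject to the usual relations, which commutes with base change.

After inverting one element of $A$, we may assume that under every homomorphism $A\to\kappa=\overline{\mathbb F}_p$ the varieties remain smooth and irreducible, $f_2$ remains nonzero, and $C$ keeps its genus and its number of punctures. Then $C_\kappa$ has positive genus or a nonconstant unit, so every morphism $\Aff^1_\kappa\to C_\kappa$ is constant.

By \cite[Lemma 1.3.2]{BMR}, the center of $\cD(X_\kappa)$ is $\cO(T^*X_\kappa^{(1)})$, where $(1)$ denotes the Frobenius twist. The functions on $X_\kappa^{(1)}$ appear in it as the $p$th powers of functions on $X_\kappa$. Thus $\Phi_\kappa$ induces a morphism
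\[
T^*Y_\kappa^{(1)}\cong T^*X_\kappa^{(1)}\to C_\kappa^{(1)}.
\]
Over $U$ the source is $U_\kappa^{(1)}\times\Aff^3$, so there the morphism factors through $U_\kappa^{(1)}$. In terms of the function fields of $C_\kappa$ and $C'_\kappa$, this says that $\Phi_\kappa(L_\kappa^p)\subset (L'_\kappa)^p$.

The graph of $X_\kappa\to C_\kappa^{(1)}$ is closed, so $L_\kappa^p$ and $\cO(X_\kappa)$ generate the coordinate ring of the generic fiber. Hence $f\in L_\kappa^p\cdot\cO(X_\kappa)$, and $\Phi_\kappa(f)$ is a differential operator with rational coefficients. Its $p$th power lies in $(L'_\kappa)^p$. Since order is additive, $\Phi_\kappa(f)$ is a function, and it follows that $\Phi_\kappa(f)\in L'_\kappa$.

Let $a_I$ and $b_I$ be the coefficients of $\Phi(f_1)$ and $\Phi(f_2)$ on $U\times\Aff^1$. We have shown that the identities
\[
a_Ib_J=a_Jb_I,\qquad b_J\,\partial_ya_J=a_J\,\partial_yb_J
\]
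hold modulo every maximal ideal of $A$. They therefore hold over $A$. So $\Phi(f_1)=g\,\Phi(f_2)$ for a rational function $g$ with $\partial_yg=0$, and $\Phi(f)=g\in L'$.
\end{proof}

\begin{prop}\label{prop:complete}
If $X$ is ruled over a complete curve $C$ of positive genus, then $\Phi(\cO(X))=\cO(Y)$.
\end{prop}

\begin{proof}
Suppose not. By Lemma~\ref{lem:alt}, $Y$ is ruled and some $P\in\Phi^{-1}(\cO(Y))$ has order $d\ge1$. By Lemma~\ref{lem:modp}, $P$ commutes with $L$, so $P\in W_x$. Let $a\xi^d$ be its symbol, with $a\in L[x]$. The derivation $\{a\xi^d,\cdot\}$ of $L[x,\xi]$ is locally nilpotent, since $\ad P$ is locally nilpotent on $L\cdot\cD(X)$. The kernel of a locally nilpotent derivation is factorially closed, so it contains $\xi$. Hence $a\in L$.

Since $P$ is regular, $ar_F^{-d}\in\cO_F$ for all $F$. If a regular function on $X$ has leading term $\ell x^n$, then $\ell r_F^n\in\cO_F$ for all $F$. So $\ell^da^n$ has no pole on $C$ and is constant. Thus $\ell$ is determined by $n$ up to a scalar, and the regular functions of degree at most $n$ in $x$ form a space of dimension at most $n+1$. This is impossible, because the monomials in two algebraically independent regular functions give quadratic growth.
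\end{proof}

\begin{prop}\label{prop:match}
Let $X$ be ruled over an affine curve $C\not\cong\Aff^1$. Then $Y$ has a ruling over $C$ for which $\Phi$ fixes $\cO(C)$ pointwise. Moreover, there are a matching and a choice of charts such that the extension of $\Phi$ over $L_F$ satisfies
\begin{equation}\label{eq:local}
\Phi(W_F^X)=W_F^Y,\qquad \Phi(\nabla_F^X)-\nabla_F^Y\in W_F^Y
\end{equation}
for every $F$.
\end{prop}

\begin{proof}
\emph{The base.} In either case of Lemma~\ref{lem:alt}, $Y$ has a ruling $Y\to C'$. By Lemma~\ref{lem:modp}, $\Phi(\cO(C))\subset L'\cap\cD(Y)=\cO(C')$. So there is a nonconstant morphism $C'\to C$, which shows that $C'$ is affine and is not $\Aff^1$. By symmetry $\Phi(\cO(C))=\cO(C')$, and we identify the two curves. Then $\Phi$ extends to an isomorphism $R_x\to R_y$ fixing $L$. It maps $W_x$ onto $W_y$, and $\Phi(\partial_t)-\partial_t\in W_y$. It also extends uniquely over any finite extension of $L$, fixing that extension.

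\emph{The components.} Fix $c\in C$, and let $F$ and $G$ range over the components of $X$ and of $Y$ over $c$. For $P\in L_F\langle x_F,\partial_{x_F}\rangle$, let $\nu_F(P)$ be the least valuation of a coefficient, normalized by $\nu_F(t_c)=1$. This is a valuation, because $W_F/sW_F$ is a domain. On $W_x$ its values generate the group $\frac1{m_F}\mathbb Z$. Put $\mu=\min_F\nu_F$ on $W_x$. Then
\[
\Lambda=W_x\cap\cO_{C,c}\cD(X)=\{\mu\ge0\},\qquad
\mu(P)=\sup\{j/n:P^n\in t_c^j\Lambda\}.
\]
Hence, if we identify $W_x$ with $W_y$ by means of $\Phi$, we also have $\mu=\min_G\nu_G$.

Choose $e_F\in\cO(X)$ equal to $1$ on $F$ and to $0$ on the other components over $c$. Since $\mu(e_F)=0$, some $G$ has $\nu_G(e_F)=0$. For nonzero $P$ and large $n$,
\[
\nu_F(P)=\mu(e_F^nP)\le\nu_G(e_F^nP)=\nu_G(P).
\]
By symmetry $\nu_G\le\nu_{F'}$ for some $F'$, and evaluating at $e_{F'}$ shows that $F'=F$. So $\nu_F=\nu_G$. This gives a bijection between the components, and it preserves multiplicities because it preserves value groups.

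\emph{The charts.} Let $F$ correspond to $G$, and put $m=m_F$. Lemma~\ref{lem:ML}, applied to $s\,t_c^{-n}$, gives $f_n\in L[x]$ with $\nu_F(f_n-s)\ge n$. Then $\nu_G$ tends to infinity on
\[
\Phi(f_n^m-t_c)=\prod_{\zeta^m=1}(\Phi(f_n)-\zeta s).
\]
Any two factors differ by an element of valuation $1/m$. So, along a subsequence, $\nu_G(\Phi(f_n)-\zeta s)\to\infty$ for one fixed $\zeta$. Replacing the chart of $G$ by a Galois conjugate, we may assume $\zeta=1$. For $P=\sum_js^jP_j$ with $P_j\in W_x$, we get
\[
\nu_F(P)=\lim_n\nu_F\Big(\sum_jf_n^jP_j\Big)=\lim_n\nu_G\Big(\sum_j\Phi(f_n)^j\Phi(P_j)\Big)=\nu_G(\Phi(P)).
\]
This is the first statement in \eqref{eq:local}.

For the second, put $k=\Phi(\nabla_F^X)-\nabla_F^Y$, which lies in $L_F\langle y_F,\partial_{y_F}\rangle$. Take a regular vector field on $X$ that is not tangent to $F$. It has the form $\alpha\nabla_F^X+\gamma\partial_{x_F}$, with $\alpha,\gamma\in\cO_F[x_F]$ and $\nu_F(\alpha)=0$. Its image
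\[
\Phi(\alpha)\nabla_F^Y+\Phi(\alpha)k+\Phi(\gamma\partial_{x_F})
\]
lies in $\cD(Y)\subset R_F^Y(0)$, and so do the first and last terms. Hence $\Phi(\alpha)k\in W_F^Y$. Since $\nu_G(\Phi(\alpha))=0$, we conclude that $k\in W_F^Y$.
\end{proof}

\section{The Residue and the Classification}

It remains to prove that this matching is admissible. We do so by attaching a differential form on $C$ to the isomorphism and computing its residues.

Let $A_1=\C\langle x,\partial_x\rangle$. Its Hochschild homology vanishes outside degree two, where it is spanned by the cycle
\[
z=1\otimes x\otimes\partial_x-1\otimes\partial_x\otimes x-1\otimes1\otimes1
\]
(see \cite{Sr,FFS}). Connes' exact sequence \cite{Lo} then gives $HH_2(A_1)\cong HC_2(A_1)$. So there is a cyclic $2$-cocycle $\tau$ with $\tau(z)\ne0$. This is a trilinear form with $\tau(a,b,c)=\tau(b,c,a)$ and
\[
\tau(ab,c,d)-\tau(a,bc,d)+\tau(a,b,cd)-\tau(da,b,c)=0 .
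\]
Put $\epsilon(a)=\tau(a,1,1)$. Taking $c=d=1$ gives $\tau(a,b,1)=\epsilon(ab)$. Hence $\tau(z)=-2\epsilon(1)$, and we may normalize $\epsilon(1)=1$. The alternating form
\[
T(a,b,c)=\tau(a,b,c)-\tau(a,c,b)
\]
is a $3$-cocycle of the Lie algebra $A_1$ \cite[Chapter 10]{Lo}, and $T(1,a,b)=\epsilon([a,b])$. We extend $\epsilon$ and $T$ multilinearly over $L$ to $W_x$.

\begin{definition}
Let $\cG(L)$ be the group of automorphisms of $R_x$ that fix $L$ pointwise. For $\Psi\in\cG(L)$ write
\[
\Psi(x)=P,\qquad\Psi(\partial_x)=Q,\qquad\Psi(\partial_t)=\partial_t-k,
\]
with $P,Q,k\in W_x$, and define
\[
\beta(\Psi)=\tfrac12\big(\epsilon(k)-T(k,P,Q)\big)\,dt .
\]
\end{definition}

This form does not depend on $t$ and is compatible with finite extensions of $L$. Since $[P,Q]=-1$, we have $\beta(\Gamma_\omega)=\omega$. Below, $\equiv$ denotes equality modulo exact forms.

\begin{lemma}\label{lem:beta}
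For $\Psi_1,\Psi_2\in\cG(L)$ one has $\beta(\Psi_1\Psi_2)\equiv\beta(\Psi_1)+\beta(\Psi_2)$. If $\Theta_{\phi,r}\in\cG(L)$ sends $x$, $\partial_x$, $\partial_t$ to $u$, $\partial_u$, $\nabla_u$, where $x=\phi+ru$, then
\[
\beta(\Theta_{\phi,r})\equiv\frac{dr}{2r}.
\]
\end{lemma}

\begin{proof}
Let $g$ lie in $L[x]$ or in $L[\partial_x]$. It is ad-nilpotent on $R_x$. We first show that $\beta(e^{\ad g}\Psi)\equiv\beta(\Psi)$. Let $P,Q,k$ be the data of $e^{\lambda\ad g}\Psi$, which are polynomials in $\lambda$. They satisfy
\begin{gather*}
\dot P=[k,P],\qquad \dot Q=[k,Q],\\
\partial_\lambda P=[g,P],\qquad\partial_\lambda Q=[g,Q],\qquad\partial_\lambda k=\dot g+[g,k].
\end{gather*}
Therefore
\begin{multline*}
\partial_\lambda T(k,P,Q)-\partial_tT(g,P,Q)=T([g,k],P,Q)-T([g,P],k,Q)\\
+T([g,Q],k,P)+T([k,P],g,Q)-T([k,Q],g,P).
\end{multline*}
By the cocycle identity for $(g,k,P,Q)$, the right side equals
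\[
-T([P,Q],g,k)=\epsilon([g,k])=\partial_\lambda\epsilon(k)-\partial_t\epsilon(g).
\]
So $\partial_\lambda\beta=\frac12\,d\big(\epsilon(g)-T(g,P,Q)\big)$, and integrating over $0\le\lambda\le1$ proves the claim.

By Dixmier's theorem \cite[Th\'eor\`eme 8.10]{Di}, the maps $e^{\ad g}$ generate the group of $L$-automorphisms of $W_x$. An element of $\cG(L)$ that is trivial on $W_x$ is one of the $\Gamma_\omega$, and these are central. So every $\Psi$ is a product of exponentials followed by some $\Gamma_\omega$, and then $\beta(\Psi)\equiv\omega$. Additivity follows.

Finally, $\Theta_{\phi,r}=e^{-\ad\phi\partial_x}\Theta_{0,r}$, so we may assume $\phi=0$. The automorphism $\Theta=\Theta_{0,r}\Gamma_{-dr/(2r)}$ acts by
\[
x\mapsto x/r,\qquad\partial_x\mapsto r\partial_x,\qquad\partial_t\mapsto\partial_t+\frac{\dot r}{r}\big(x\partial_x+\tfrac12\big).
\]
Regard $\cF$ as an element of $\cG(L)$ by renaming $y$ as $x$. It changes the sign of $x\partial_x+\frac12$, and $\cF\Theta\cF^{-1}=\Theta^{-1}$. Hence $\beta(\Theta)\equiv0$, as required.
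\end{proof}

We can now state and prove the classification.

\begin{theorem}\label{thm:main}
Let $X$ and $Y$ be smooth complex affine surfaces.
\begin{enumerate}
\item If $X$ has no ruling, or has a ruling over a complete curve of positive genus, then every isomorphism $\cD(X)\to\cD(Y)$ maps $\cO(X)$ onto $\cO(Y)$. In particular, $\cD(X)\cong\cD(Y)$ if and only if $X\cong Y$.
\item If $X$ has a ruling over an affine curve $C\not\cong\Aff^1$, then $\cD(X)\cong\cD(Y)$ if and only if $Y$ has a ruling over $C$ that can be admissibly matched with the ruling of $X$.
\item The ``if'' statement in (2) also holds for $C=\Aff^1$.
\end{enumerate}
\end{theorem}

\begin{proof}
Part (1) follows from Lemma~\ref{lem:alt} and Proposition~\ref{prop:complete}. Part (3) and the ``if'' statement in (2) are Proposition~\ref{prop:suff}.

For the converse in (2), take the ruling, matching and charts of Proposition~\ref{prop:match}. Renaming $y$ as $x$, we regard $\Phi$ as an element of $\cG(L)$. For a component $F$ over $c$, consider
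\[
\Psi_F=\Theta_{\chi_F,q_F}^{-1}\circ\Phi\circ\Theta_{\phi_F,r_F}\in\cG(L_F).
\]
By \eqref{eq:local}, its data $P,Q,k$ with respect to the parameter $s$ have coefficients in $\cO_F$. So $\beta(\Psi_F)$ has no pole at $s=0$. Exact forms have no residue, and Lemma~\ref{lem:beta} gives
\[
0=\res_{s=0}\beta(\Psi_F)=m_F\res_c\beta(\Phi)+\tfrac12\ord_s(r_F/q_F).
\]
Thus $\ord_s(r_F/q_F)/m_F$ is a rational number that depends only on $c$. By \eqref{eq:canon}, the matching is admissible.
\end{proof}

\section{Examples}

\subsection{Danielewski surfaces}

For $n\ge1$ let $Z_n$ be the smooth surface $t^nz=w^2-1$ in $\Aff^3$. Fieseler \cite{Fi} showed that no two of these are homeomorphic.

\begin{corollary}\label{cor:dan}
The rings $\cD(Z_n)$ are all isomorphic. In every dimension $d\ge2$ there are infinitely many pairwise non-isomorphic smooth affine varieties with isomorphic rings of differential operators.
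\end{corollary}

\begin{proof}
The function $t$ is a ruling of $Z_n$ over $\Aff^1$. Its only degenerate fiber consists of the two reduced lines $t=0$, $w=\pm1$. The canonical class of a smooth affine hypersurface is trivial, so the obvious matchings are admissible and Theorem~\ref{thm:main}(3) applies.

The varieties $Z_n\times(\C^*)^{d-2}$ then have isomorphic rings as well. The units of $\cO(Z_n)$ are constant, so an isomorphism between two of these products induces an automorphism of the torus and an isomorphism of the fibers over it. Hence they are pairwise non-isomorphic.
\end{proof}

The isomorphisms are explicit. Let $X=Z_2$, and let $Y=Z_1$ with its coordinate $w$ renamed $v$. Take $x=w$ and $y=v/t^3$. The phase of Lemma~\ref{lem:glue} can be chosen to be
\[
S=\frac{(w-v)^2}{2t^3}-\frac{(v^2-1)^2}{8t^3},
\]
and $P\mapsto t^{-2}\Phi_S(P)\,t^2$ is an isomorphism $\cD(Z_2)\to\cD(Z_1)$. For instance, it fixes $t$ and sends
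\[
w\mapsto\tfrac12v(3-v^2)-t^3\partial_v,\qquad
t^2\partial_w\mapsto\frac{v(v^2-1)}{2t}+t^2\partial_v .
\]

\subsection{Line bundles}

Let $C$ be an affine curve of positive genus. A surface can be matched with $C\times\Aff^1$ exactly when it is an $\Aff^1$-bundle over $C$. Such a bundle has a section because $C$ is affine, and the matching is automatically admissible. So the surfaces $Y$ with
\[
\cD(Y)\cong\cD(C)\otimes A_1
\]
are precisely the total spaces of the line bundles on $C$. The classical Fourier transform accounts only for the isomorphism between the rings of a bundle and of its dual.

These surfaces form uncountably many isomorphism classes. Indeed, the fibers of the ruling are the only affine lines in $Y$, so the canonical class of $Y$ determines the bundle up to the finite group $\operatorname{Aut}C$, while $\operatorname{Pic}C$ is uncountable.

\subsection{The role of the canonical class}

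Let $C=\Aff^1\setminus\{1\}$, with coordinate $t$, and let $a,b\ge1$. Glue two copies of $C\times\Aff^1$, with fiber coordinates $x_+$ and $x_-$, over $t\ne0$ by
\[
x=t^ax_+=1+t^bx_- .
\]
The result $X_{a,b}$ is affine, because the map $(t,x)$ to $C\times\Aff^1$ is affine over each of the open sets $x\ne0$ and $x\neq1$. Its only degenerate fiber is $F_++F_-$, and its canonical divisor is $aF_++bF_-$. All these surfaces can be matched, but Theorem~\ref{thm:main}(2) gives
\[
\cD(X_{a,b})\cong\cD(X_{a',b'})\iff|a-b|=|a'-b'| .
\]

\section{Closing Remarks}

The anti-isomorphism attached to a kernel is usually used to turn one eigenvalue equation into another. When the kernel varies along a curve, it also transports the ring of differential operators from one surface to another. Over an affine base other than $\Aff^1$, every surface with the same ring is reached in this way.

The classification is not complete for the rational surfaces ruled over $\Aff^1$ or $\PP^1$. For these we have only the sufficient condition of Theorem~\ref{thm:main}(3). The conclusion of Lemma~\ref{lem:modp} fails for them in general, as the Fourier transform of $\cD(\Aff^2)$ shows, so different invariants will be needed. It would also be interesting to classify the same rings up to Morita equivalence.

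\end{document}
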